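\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{On indecomposable subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\newtheorem*{thma}{Theorem}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\begin{document}

\maketitle

\begin{abstract}
For every $1\le p<2$ we construct an infinite dimensional subspace of $L_p$ on which every operator is a multiple of the identity plus a strictly singular operator with compact square. This subspace is indecomposable, it is not isomorphic to its hyperplanes, and every operator on it has a non-trivial closed invariant subspace.
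\end{abstract}

\section{Introduction}

A theorem of Aldous \cite{A}, extended to stable spaces by Krivine and Maurey \cite{KM}, says that every infinite dimensional subspace of $L_p=L_p[0,1]$, $1\le p<\infty$, contains some $\ell_q$. (All subspaces are closed.) At the other extreme, Gowers and Maurey \cite{GM} built a space all of whose subspaces are \emph{indecomposable}, that is, not the direct sum of two infinite dimensional subspaces. In between, the structure of a space is governed by the decompositions of its subspaces. Gowers \cite{G} proved that if all infinite dimensional subspaces are decomposable, then the space contains an unconditional basic sequence. Androulakis, Kalton and Tcaciuc \cite{AKT} proved that if each of them contains an absolute Schauder decomposition with infinite dimensional summands, then the space contains $c_0$ or some $\ell_q$.

These theorems produce subspaces and say nothing about how they sit in the whole space. For a part of the $L_p$ scale much more is true. Kadec and Pe{\l}czy\'nski \cite{KaP} proved

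\begin{thma}[Kadec--Pe{\l}czy\'nski]
Let $X$ be an infinite dimensional subspace of $L_p$, $2\le p<\infty$, or a non-reflexive subspace of $L_p$, $p=1$. Then $X$ contains a complemented copy of $\ell_p$ or $\ell_2$.
\end{thma}

Such a space $X$ is decomposable and isomorphic to its hyperplanes. This leaves the reflexive subspaces of $L_p$ for $1\le p<2$. Here the copies of $\ell_q$ need not be complemented, as the twisted sum $Z_q$ of Kalton and Peck shows \cite{KP,K1}. However, $Z_q$ still has an unconditional decomposition into two dimensional subspaces.

We show that the phenomenon of Gowers and Maurey occurs inside $L_p$. In Theorem \ref{main} we construct, for $1\le p<q<2$, an $\ell_q$-saturated subspace $X$ of $L_p$ on which every operator is a strictly singular perturbation of a multiple of the identity, and on which the product of any two strictly singular operators is compact. Thus $X$ is indecomposable, although each of its infinite dimensional subspaces contains decompositions of the strong kind considered in \cite{AKT}. In Corollary \ref{cor1} we deduce that $X$ is isomorphic to none of its proper subspaces, and that every operator on $X$ has a non-trivial closed invariant subspace. In Corollary \ref{cor2} we conclude that $L_p$ has an infinite dimensional indecomposable subspace if and only if $p<2$.

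The closest earlier examples are the uniformly convex hereditarily indecomposable space of Ferenczi \cite{F} and the indecomposable, unconditionally saturated space of Argyros and Manoussakis \cite{AMa}. Separable spaces on which every operator has an invariant subspace were found by Argyros and Haydon \cite{AH} and, in the reflexive case, by Argyros and Motakis \cite{AMo}; these two spaces are not superreflexive. We know of no earlier indecomposable subspace of $L_p$, and of no earlier separable uniformly convex space with this invariant subspace property (finite dimensional spaces aside).

We do not use implicitly defined norms. The space $X$ is a twisted sum of $\ell_q$ and a subspace of $\ell_q$, of the type introduced in \cite{KP}. The idea of embedding such sums into $L_p$ is Kalton's \cite{K1}, as is the use of oscillating twisting functions \cite{K2}, and their description by a convex modular appears in \cite{ACK}. We let the twisting function oscillate at infinitely many frequencies, each of which forces every operator to preserve a prescribed subspace asymptotically. As in linear algebra \cite{B}, taking graphs for these subspaces yields commutation relations, though only asymptotic ones. To obtain exact relations we use a vector valued version of Szankowski's construction \cite{S} of a subspace of $\ell_q$ without the approximation property. The tree, the partitions and the averaging over signs in Theorem \ref{trace} are modelled on his.

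\section{The main results}

The scalar field $\K$ is $\R$ or $\mathbb C$, and $1<p<q<2$ are fixed. The letter $C$ denotes constants that depend only on $p$, $q$ and the space under consideration, and $\approx$ means equivalence up to such constants. Put $M(u)=(1+u^2)^{p/2}-1$. This Orlicz function is equivalent to $\min(u^2,u^p)$ and satisfies
\begin{equation}\label{delta2}
\min(c^p,c^2)M(u)\le M(cu)\le\max(c^p,c^2)M(u)\qquad(c,u\ge0).
\end{equation}
We need two classical embedding theorems. For (i) see \cite[Section 8]{JMST} or \cite[II, Section 2.f]{LT}, and for (ii) see \cite{FLM}. The complex versions follow from the real ones.

\begin{theo}\label{classical}
{\rm (i)} The Orlicz space $L_M(0,\infty)=L_p(0,\infty)+L_2(0,\infty)$ embeds isomorphically into $L_p$.\newline
{\rm (ii)} For every $d$ there are $N\le Cd$ and a linear map $G:\ell_2^d\to\ell_q^N$ with $\|\xi\|_2\le\|G\xi\|_q\le C\|\xi\|_2$ for all $\xi$.
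\end{theo}

We write $\ell_q=\ell_q(\Z)$, with unit vectors $e_\nu$. Let $H=\ell_2(\{0,1,2,\dots\})$, with norm $|\cdot|$ and bilinear pairing $b\cdot b'=\sum_jb_jb'_j$. For $j\ge1$ put $\omega_j=2^{-2^j}$ and $\Lambda_j=2^{-j-1}/\omega_j$. Define $\vphi=(\vphi_j)_{j\ge0}:\R\to H$ by
\[
\vphi_0(\tau)=\tau/2,\qquad \vphi_j(\tau)=\Lambda_j\sin(\omega_j\tau)\quad(j\ge1).
\]
Then $\vphi(0)=0$ and $\vphi$ is $1$-Lipschitz. For $(a,b)\in\K\oplus_2H$ put
\[
\rho(a,b)=\int_\R M\Big(e^\tau\,\big|(a-\vphi(\tau)\cdot b,\ b)\big|\Big)\,e^{-q\tau}\,d\tau .
\]
Expressions such as $\vphi(-\log|b|)\cdot b$ are read as $0$ when $b=0$.

\begin{lem}\label{modular}
$\rho(a,b)\approx|b|^q+\big|a-\vphi(-\log|b|)\cdot b\big|^q$.
\end{lem}

\pf For $b=0$ this is a change of variable. Let $b\ne0$ and $\gamma(\tau)=|(a-\vphi(\tau)\cdot b,\,b)|$. The function $\gamma$ is $|b|$-Lipschitz and $\gamma\ge|b|$. Hence $\gamma(\tau')\le(1+|\tau-\tau'|)\gamma(\tau)$ for all $\tau,\tau'$. Put $m=\gamma(-\log|b|)$ and $\tau_0=-\log m$. Then
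\[
|\gamma(\tau_0)-m|\le|b|\log(m/|b|)\le m/e,
\]
and therefore
\[
\frac1{2(1+|\tau|)}\le\frac{\gamma(\tau_0+\tau)}m\le2(1+|\tau|).
\]
Now $\rho(a,b)=m^q\int M\big(e^\tau\gamma(\tau_0+\tau)/m\big)e^{-q\tau}d\tau$. Since $p<q<2$, the last integral lies between two positive finite constants. \epf

Let $Z$ be the space of all sequences $x=(v,y)=(v_\nu,y_\nu)_{\nu\in\Z}$ in $\K\oplus_2H$ such that $\rho(x):=\sum_\nu\rho(v_\nu,y_\nu)<\infty$, with the norm $\|x\|=\inf\{c>0:\rho(x/c)\le1\}$. By (\ref{delta2}),
\begin{equation}\label{normrho}
\min(\|x\|^p,\|x\|^2)\le\rho(x)\le\max(\|x\|^p,\|x\|^2).
\end{equation}
So the finitely supported sequences are dense in $Z$, and the convex function $\rho$ is Lipschitz on bounded sets. By Lemma \ref{modular} the norm of $Z$ is equivalent to the Hilbert norm on each single coordinate. By Fatou's lemma $Z$ is complete.

By its definition, $Z$ is isometric to a subspace of the Orlicz space of Hilbert space valued functions $L_M(\mu;\K\oplus_2H)$, where $\mu$ is the product of the counting measure on $\Z$ and $e^{-q\tau}d\tau$. Replace an orthonormal basis of $\K\oplus_2H$ by independent standard $\K$-valued Gaussian variables. By (\ref{delta2}) this embeds $L_M(\mu;\K\oplus_2H)$ into a scalar space $L_M$ over a separable $\sigma$-finite measure space. Theorem \ref{classical}(i) now shows that
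\begin{equation}\label{embed}
Z\ \text{is isomorphic to a subspace of}\ L_p.
\end{equation}
In particular $Z$ is reflexive. By Lemma \ref{modular} and (\ref{normrho}), neither the set $Z$ nor its topology depends on the choice of $p\in(1,q)$.

For $y\in\ell_q(H)$ and $h\ge0$ define a scalar sequence $F_hy$ by
\[
(F_hy)_\nu=\vphi(h-\log|y_\nu|)\cdot y_\nu ,
\]
and put $\Delta_hy=F_hy-F_0y$. These maps are not linear. We have $|(\Delta_hy)_\nu|\le h|y_\nu|$, and Lemma \ref{modular} gives, uniformly in $h$,
\begin{equation}\label{scale}
e^{qh}\rho\big(e^{-h}(v,y)\big)\approx\|y\|^q+\|v-F_hy\|^q .
\end{equation}
Hence $(v,y)\mapsto y$ is a bounded operator from $Z$ onto $\ell_q(H)$. Its kernel $V=\{(v,0):v\in\ell_q\}$ will be identified with $\ell_q$.

Let $W$ be a Banach space and let $(A_j)_{j\ge0}$ be a bounded sequence of operators from $W$ to $\ell_q$. Define $A:W\to\ell_q(H)$ by
\[
(Aw)_\nu=\big(2^{-j}(A_jw)_\nu\big)_{j\ge0}.
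\]
We call $(A_j)$ \emph{admissible} if $A$ is an isomorphic embedding, $A_0$ has a bounded linear right inverse, and every term of the sequence occurs in it infinitely often. In this case we put
\[
X=\{(v,y)\in Z:\ y\in A(W)\},\qquad Q:X\to W,\quad Q(v,Aw)=w .
\]
Then $X$ is a closed subspace of $Z$, and $Q$ is a bounded surjection with kernel $V$.

Fix a free ultrafilter on $\mathbb N$; all limits in the index $i$ are taken along it. For a reflexive space $Y$ let $\widehat Y$ be the subspace of the ultrapower of $Y$ formed by the classes $[x_i]$ of bounded sequences with weak limit $0$. An operator $R$ between reflexive spaces induces an operator $\widehat R[x_i]=[Rx_i]$, and $R$ is compact if and only if $\widehat R=0$. By the open mapping theorem, $\ker\widehat Q=\widehat V$.

Because of the factors $2^{-j}$, each coordinate map $X\to\K\oplus_2H$ is compact. Since $X$ is reflexive, a bounded sequence in $X$ therefore has weak limit $0$ if and only if each of its coordinates tends to $0$ in norm. For $\hat x=[x_i]\in\widehat X$ we put $\rho(\hat x)=\lim_i\rho(x_i)$, which does not depend on the representative.

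\begin{lem}\label{bound}
Let $T$ be an operator on $X$ with $\|T\|\le1$. If $\hat x\in\widehat X$ and $\rho(\hat x)\le1$, then $\rho(\widehat T\hat x)\le2\rho(\hat x)$.
\end{lem}

\pf If $\hat x=[x_i]\in\widehat X$, then $\lim_i\rho(x+x_i)=\rho(x)+\rho(\hat x)$ for every $x\in Z$. This is clear for finitely supported $x$, since $\rho$ is additive on disjointly supported vectors and Lipschitz on bounded sets, and it follows in general by density. Consequently
\[
\lim_{i_1}\dots\lim_{i_N}\rho(x_{i_1}+\dots+x_{i_N})=N\rho(\hat x),
\]
and the same holds for the sequence $(Tx_i)$.

We may assume that $\hat x\neq0$. Let $N=\lfloor1/\rho(\hat x)\rfloor$. By (\ref{normrho}) the iterated limit of $\|x_{i_1}+\dots+x_{i_N}\|$ is at most $1$. Hence so is that of $\|Tx_{i_1}+\dots+Tx_{i_N}\|$, and (\ref{normrho}) gives $N\rho(\widehat T\hat x)\le1$. Finally, $1/N\le2\rho(\hat x)$. \epf

\begin{theo}\label{kernels}
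Let $(A_j)$ be admissible and let $T$ be an operator on $X$. Then:\newline
{\rm (i)} $\widehat Q$ is onto and $\widehat T(\widehat V)\subseteq\widehat V$. Thus $\widehat T$ restricts to an operator $T_V$ on $\widehat V=\widehat{\ell_q}$, and it induces an operator $T_W$ on $\widehat W$ with $T_W\widehat Q=\widehat Q\widehat T$.\newline
{\rm (ii)} $T_V\widehat A_0=\widehat A_0T_W$.\newline
{\rm (iii)} $T_W(\ker\widehat A_j)\subseteq\ker\widehat A_j$ for every $j$.
\end{theo}

\pf Assume that $\|T\|\le1$. Let $\hat w=[w_i]\in\widehat W$ and $y_i=Aw_i$. All the assertions are homogeneous in $\hat w$. By (\ref{scale}) we may therefore assume that $\|y_i\|\le1$ and $\rho(e^{-h}(F_hy_i,y_i))\le e^{-qh}$ for all $i$ and all $h\ge0$. For fixed $h$ the sequence $(F_hy_i,y_i)$ is bounded and its coordinates tend to $0$, so it defines an element $\hat x_h\in\widehat X$. We have
\[
\widehat Q\hat x_h=\hat w,\qquad \hat x_h-\hat x_0=[\Delta_hy_i]\in\widehat V .
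\]
In particular $\widehat Q$ is onto. Lemma \ref{bound} gives $\rho(e^{-h}\widehat T\hat x_h)\le2e^{-qh}$. By (\ref{scale}), every representative $(v_i',y_i')$ of $\widehat T\hat x_h$ then satisfies
\begin{equation}\label{image}
\lim_i\big(\|y'_i\|+\|v'_i-F_hy'_i\|\big)\le C,
\end{equation}
with $C$ independent of $h$. We also note that for every $w\in W$ and $h>0$,
\begin{equation}\label{drift}
\Big\|\frac1h\Delta_h(Aw)-\frac12A_0w\Big\|\le\veps(h)\|Aw\|,
\end{equation}
where $\veps(h)=\sum_{j\ge1}\min(2^{-j-1},2\Lambda_j/h)$ tends to $0$ as $h\to\infty$.

(i) By (\ref{image}), $\|\widehat Q\widehat T[\Delta_hy_i]\|\le C$. Divide by $h$ and let $h\to\infty$. By (\ref{drift}) we get $\widehat Q\widehat T\widehat A_0\hat w=0$. Since $\widehat A_0$ maps $\widehat W$ onto $\widehat V$, this proves (i).

(ii) From now on write $T(F_0y_i,y_i)=(v_i',y_i')$ and $y_i'=Aw_i'$. Then $[w'_i]=T_W\hat w$ and $\|y_i'\|\le C$. If $T_V[\Delta_hy_i]=[u_i]$, then $(v'_i+u_i,y'_i)$ represents $\widehat T\hat x_h$. Apply (\ref{image}) to this representative and to the representative $(v_i',y_i')$ of $\widehat T\hat x_0$. Subtracting, we obtain
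\begin{equation}\label{inter}
\big\|T_V[\Delta_hy_i]-[\Delta_hy_i']\big\|\le C\qquad(h\ge0).
\end{equation}
Dividing by $h$ and using (\ref{drift}) gives (ii).

(iii) Let $j\ge1$ and $h=\pi/\omega_j$, and consider
\[
\psi(\tau)=\vphi(\tau)-2\vphi(\tau+h)+\vphi(\tau+2h).
\]
Clearly $\psi_0=0$ and $\psi_j(\tau)=4\Lambda_j\sin(\omega_j\tau)$. For $1\le m<j$ we have $\psi_m=0$, because $\omega_m/\omega_j$ is an even integer. For $m>j$ we have $\omega_m\le\omega_j^2$, so $|\psi_m|\le h^2\Lambda_m\omega_m^2\le\pi^22^{-m-1}$. For $r\in\{0,h/2\}$ put
\[
\Psi_ry=\Delta_ry-2\Delta_{r+h}y+\Delta_{r+2h}y,
\]
so that $(\Psi_ry)_\nu=\psi(r-\log|y_\nu|)\cdot y_\nu$. If $y=Aw$, it follows that
\[
\Big|(\Psi_ry)_\nu-2^{2-j}\Lambda_j\sin\big(\omega_j(r-\log|y_\nu|)\big)(A_jw)_\nu\Big|\le C|y_\nu|,
\]
with $C$ independent of $j$. The two values of $r$ give the sine and the cosine of the same angle. Since $|\sin|+|\cos|\ge1$,
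\[
2^{2-j}\Lambda_j\|A_jw\|-C\|y\|\ \le\ \|\Psi_0y\|+\|\Psi_{h/2}y\|\ \le\ 2^{3-j}\Lambda_j\|A_jw\|+C\|y\| .
\]
Suppose that $\widehat A_j\hat w=0$. The right-hand inequality gives $\|[\Psi_ry_i]\|\le C$. By (\ref{inter}), $\|[\Psi_ry'_i]\|\le C$, and now the left-hand inequality gives
\[
2^{-j}\Lambda_j\,\|\widehat A_jT_W\hat w\|\le C .
\]
Each operator of the sequence occurs with arbitrarily large indices $j$, and $2^{-j}\Lambda_j\to\infty$. This proves (iii). \epf

We now choose $W$ and the operators $A_j$. Let $D_n=\{0,1\}^n$ and $D=\bigcup_{n\ge0}D_n$. For $t\in D$ and $\beta\in\{0,1\}$, the word $t\beta$ is $t$ followed by $\beta$, and $t^-$ is $t$ with its last digit removed. Every integer $k\ge0$ can be written uniquely as
\[
k=\langle n,\beta,l\rangle:=8n+4\beta+l,\qquad n\ge0,\quad\beta\in\{0,1\},\quad l\in\{0,1,2,3\}.
\]
We call $n$ the \emph{level} of $k$, and we put
\[
I_k=\{r:\ 1\le r\le n-1,\ \ r\equiv k\ ({\rm mod}\ 24)\}.
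\]
Two words of $D_n$ are in the same \emph{$k$-class} if their digits agree at all positions in $I_k$. Apply Theorem \ref{classical}(ii) to each $k$-class, using disjoint sets of coordinates. We obtain a set $\Gamma_k$ with $|\Gamma_k|\le C2^n$ and vectors $g_{k,t}\in\ell_q(\Gamma_k)$, $t\in D_n$, with the following two properties.

\begin{itemize}
\item[(G1)] If $P\subseteq D_n$ lies in one $k$-class, then $\|\sum_{t\in P}\pm g_{k,t}\|\le C|P|^{1/2}$ for all signs.
\item[(G2)] If $P\subseteq D_n$ meets each $k$-class at most once, then $\sum_{t\in P}|\xi_t|^q\le\|\sum_{t\in D_n}\xi_tg_{k,t}\|^q$ for all scalars $\xi_t$.
\end{itemize}

Let $\Gamma$ be the disjoint union of the sets $\Gamma_k$, and fix a bijection $\kappa:\Gamma\times\Z\to\Z$. For $g\in\ell_q(\Gamma)$ and $v\in\ell_q$, let $g\otimes v\in\ell_q$ have the coordinate $g_\gamma v_\nu$ at the place $\kappa(\gamma,\nu)$.

We use four operators on $\ell_q$: $U_0=0$, $U_1=I$, the shift $U_2e_\nu=e_{\nu+1}$, and the isometry $U_3$ that changes the sign of the coordinate with index $0$. For a function $f:D\to\ell_q$ with $f(\emptyset)=0$ and for $k=\langle n,\beta,l\rangle$ put
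\[
d_kf(t)=f(t\beta)-U_lf(t)\quad(t\in D_n),\qquad Jf=\sum_k\sum_tg_{k,t}\otimes d_kf(t).
\]
Each coordinate of $Jf$ is a finite sum. Let $E$ be the space of those $f$ for which $\|f\|:=\|Jf\|_q<\infty$. Applying (G2) for each $\nu\in\Z$ and adding, we get
\begin{equation}\label{lower}
\sum_{t\in P}\|d_kf(t)\|^q\le\|f\|^q\quad\text{if $P$ meets each $k$-class at most once.}
\end{equation}
The case $l=0$ shows that $\|f(s)\|\le\|f\|$ for all $s\in D$. So $E$ is a Banach space, by Fatou's lemma, and $J$ embeds it isometrically into $\ell_q$.

Let $W=E\oplus_q\ell_q$. Let $(A_j)$ list each of the operators
\begin{equation}\label{arrows}
(f,u)\ \longmapsto\quad u,\qquad Jf,\qquad u-Jf,\qquad u-f(s)\quad(s\in D,\ s\ne\emptyset)
\end{equation}
infinitely often, starting with $A_0(f,u)=u$. This sequence is admissible. \emph{From now on $X$ is the space associated with it.} By the definition of $A$ there are vectors $b_*,b_s\in H$ with $|b_*|\le1$ and $\sum_s|b_s|\le1$ such that
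\begin{equation}\label{formA}
(A(f,0))_\nu=(Jf)_\nu\,b_*+\sum_{s\neq\emptyset}f(s)_\nu\,b_s .
\end{equation}

For $s\ne\emptyset$ let $\delta_sv\in E$ be the function equal to $v$ at $s$ and to $0$ elsewhere. We have to lift these functions to $X$ in a way that preserves the cancellations between them. For $c\in\K$ and $b\in H$ put
\[
\zeta(c,b)=\big(c\,\vphi(-\log|c|)\cdot b,\ cb\big)\in\K\oplus_2H,\qquad\zeta(0,b)=0 .
\]
This expression is linear in $b$, and it tends to $0$ as $c\to0$. Let $\Sigma$ be the set of finitely supported unit vectors of $\ell_q$. For $v\in\Sigma$ put $\zeta(v,b)=(\zeta(v_\nu,b))_\nu\in Z$. If $g\in\ell_q(\Gamma)$ is finitely supported, let $\Theta(g,v)\in Z$ have the coordinate $\zeta(v_\nu,g_\gamma b_*)$ at the place $\kappa(\gamma,\nu)$. Note that $\Theta(g,v)$ is linear in $g$.

\begin{lem}\label{lift}
Let $v\in\Sigma$ and $b\in H$, and let $g\in\ell_q(\Gamma_k)$, where $k$ has level $n$. Then
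\[
\|\zeta(v,b)\|\le C|b|\qquad\text{and}\qquad\|\Theta(g,v)\|\le C(n+1)^2\|g\| .
\]
\end{lem}

\pf By linearity we may assume that $|b|=\|g\|=1$. The function $\theta(u)=u(1-\log u)$, with $\theta(0)=0$, is increasing on $[0,1]$. Since $\vphi$ is $1$-Lipschitz, Lemma \ref{modular} gives
\[
\rho(\zeta(c,b'))\le C|c|^q\,\theta(|b'|)^q\qquad(c\in\K,\ |b'|\le1).
\]
Hence $\rho(\zeta(v,b))\le C$. Let $N=|\Gamma_k|$. Separating the coordinates with $|g_\gamma|\ge1/N$ from the others, we get
\[
\rho(\Theta(g,v))\le C\sum_\gamma\theta(|g_\gamma|)^q\le C(1+\log N)^q+CN\theta(1/N)^q\le C(n+1)^2 .
\]
It remains to note that $\|x\|\le\max(1,\rho(x))$ for all $x\in Z$. \epf

For $n\ge1$, $s=s^-\beta\in D_n$ and $v\in\Sigma$ define
\begin{equation}\label{zs}
z_s(v)=\zeta(v,b_s)+\sum_{l=0}^3\Theta\big(g_{\langle n-1,\beta,l\rangle,s^-},\,v\big)-\sum_{\beta'=0}^1\sum_{l=1}^3\Theta\big(g_{\langle n,\beta',l\rangle,s},\,U_lv\big).
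\end{equation}
If each $\Theta(g,v')$ is replaced by $g\otimes v'$, the last two terms add up to $J(\delta_sv)$. By (\ref{formA}), the second component of $z_s(v)$ is therefore $A(\delta_sv,0)$. In other words,
\[
z_s(v)\in X\qquad\text{and}\qquad Qz_s(v)=(\delta_sv,0).
\]

\begin{theo}\label{trace}
Let $R:X\to E$ be an operator. For $n\ge1$ and $v\in\Sigma$ put
\[
R_n(v)=2^{-n}\sum_{t\in D_n}\big(Rz_t(v)\big)(t)\ \in\ \ell_q .
\]
Then the maps $R_n$ converge uniformly on $\Sigma$ to a bounded map $R_\infty$, and $R_\infty(U_lv)=U_lR_\infty(v)$ for $l=2,3$ and all $v\in\Sigma$.
\end{theo}

\pf Assume that $\|R\|\le1$, and put $\alpha_n=n^2\,2^{-n(1/q-1/2)/24}$. Since $q<2$, we have $\sum_n\alpha_n<\infty$. Fix $n\ge1$, $\beta\in\{0,1\}$, $l\in\{1,2,3\}$ and $v\in\Sigma$. We consider three choices of vectors $x_t\in X$ and operators $O_t:E\to\ell_q$, indexed by $t\in D_n$, together with an integer $k_0$:
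\[
\begin{array}{llll}
{\rm(a)}&x_t=z_t(v),&O_tf=f(t\beta),&k_0=\langle n,\beta,0\rangle;\\[2pt]
{\rm(b)}&x_t=z_{t\beta}(U_lv),&O_tf=f(t),&k_0=\langle n-1,t_n,0\rangle;\\[2pt]
{\rm(c)}&x_t=z_t(v)+z_{t\beta}(U_lv),&O_tf=f(t\beta)-U_lf(t),&k_0=\langle n,\beta,l\rangle.
\end{array}
\]
Here $t_n$ is the last digit of $t$. We claim that in each case
\begin{equation}\label{claim}
\Big\|2^{-n}\sum_{t\in D_n}O_tRx_t\Big\|\le C\alpha_n .
\end{equation}

Split $D_n$ according to the last digit; on each half $k_0$ is constant. Split each half further by fixing all the digits at positions outside $I_{k_0}\subseteq\{1,\dots,n-1\}$. Let $K$ be one of the resulting sets and let $m=|K|=2^{|I_{k_0}|}$. Then $m\ge2^{n/24}/4$, and it suffices to estimate the average of $O_tRx_t$ over $K$.

We have $O_tf=d_{k_0}f(t)$ in cases (a) and (c), and $O_tf=d_{k_0}f(t^-)$ in case (b). Distinct words of $K$ differ on $I_{k_0}$. So (\ref{lower}) and H\"older's inequality give
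\begin{equation}\label{functionals}
\sum_{t\in K}\|O_tf\|\le m^{1-1/q}\|f\|\qquad(f\in E).
\end{equation}

Next let $\veps_t=\pm1$, and expand $\sum_{t\in K}\veps_tx_t$ by (\ref{zs}). The terms involving $\zeta$ have total norm at most $C$, by Lemma \ref{lift} and because $\sum_s|b_s|\le1$. Since $\Theta$ is linear in its first variable, what remains is a sum of at most $20$ terms of the form
\[
\pm\,\Theta\Big(\sum_{t\in K}\veps_tg_{k,t^*},\ v'\Big),\qquad v'\in\Sigma,
\]
where $k$ has level $n-1$, $n$ or $n+1$, and $t^*$ stands for $t^-$, $t$ or $t\beta$ respectively. In cases (a) and (b) no term has $k=k_0$. In case (c) exactly two terms have $k=k_0$. Both have $v'=U_lv$ and their signs are opposite, so they cancel.

The integers of these three levels are $24$ consecutive integers. Hence $I_k\cap I_{k_0}=\emptyset$ in each remaining term. The words $t^*$, $t\in K$, are then distinct and lie in a single $k$-class. By (G1) and Lemma \ref{lift},
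\begin{equation}\label{vectors}
\Big\|\sum_{t\in K}\veps_tx_t\Big\|\le Cn^2m^{1/2}.
\end{equation}
Averaging over all choices of signs and using (\ref{functionals}) and (\ref{vectors}), we obtain
\[
\Big\|\frac1m\sum_{t\in K}O_tRx_t\Big\|
=\frac1m\Big\|\mathop{\rm Ave}_{\veps}\sum_{t\in K}\veps_tO_tR\Big(\sum_{t'\in K}\veps_{t'}x_{t'}\Big)\Big\|
\le Cn^2m^{1/2-1/q}\le C\alpha_n .
\]
This proves (\ref{claim}).

Now take the vector $O_tRx_t$ of case (c), subtract that of case (a), and add $U_l$ applied to that of case (b). The result is
\[
\big(Rz_{t\beta}(U_lv)\big)(t\beta)-U_l\Big(\big(Rz_t(v)\big)(t)\Big).
\]
Averaging over $t\in D_n$ and $\beta\in\{0,1\}$, we conclude from (\ref{claim}) that
\[
\|R_{n+1}(U_lv)-U_lR_n(v)\|\le C\alpha_n\qquad(v\in\Sigma,\ l=1,2,3).
\]
Each $R_n$ is bounded on $\Sigma$ by Lemma \ref{lift}. The case $l=1$ gives the uniform convergence, and the cases $l=2,3$ give the two relations. \epf

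\begin{theo}\label{main}
Let $1<q<2$. There is an infinite dimensional reflexive Banach space $X$, real or complex, which embeds isomorphically into $L_p$ for every $1\le p<q$ and has the following properties.\newline
{\rm (i)} Every operator on $X$ has the form $\lambda I+S$ with $\lambda\in\K$ and $S$ strictly singular.\newline
{\rm (ii)} The product of any two strictly singular operators on $X$ is compact.\newline
{\rm (iii)} $X$ is indecomposable.\newline
{\rm (iv)} Every infinite dimensional subspace of $X$ contains a copy of $\ell_q$.
\end{theo}

\pf Let $X$ be the space constructed above. By (\ref{embed}) it embeds into $L_p$ for every $1<p<q$. It embeds into $L_1$ because these spaces $L_p$ do.

Let $T$ be an operator on $X$, and apply Theorem \ref{kernels}(iii) to the operators (\ref{arrows}). The first two show that $T_W=T_1\oplus T_2$ on $\widehat W=\widehat E\oplus\widehat{\ell_q}$. The others show that $T_W$ preserves the graphs of $\widehat J$ and of $\widehat{\rm ev}_s$, where ${\rm ev}_sf=f(s)$. That is,
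\begin{equation}\label{graphs}
\widehat JT_1=T_2\widehat J,\qquad\widehat{\rm ev}_sT_1=T_2\,\widehat{\rm ev}_s\quad(s\ne\emptyset).
\end{equation}

Let $R:X\to E$ be the first component of $QT$. Suppose that $v_i\in\Sigma$ and that $(v_i)$ has weak limit $0$. For fixed $t\neq\emptyset$ the sequence $(z_t(v_i))_i$ is bounded and its coordinates tend to $0$. So it defines an element of $\widehat X$, which $\widehat Q$ maps to $([\delta_tv_i],0)$. Hence $[Rz_t(v_i)]=T_1[\delta_tv_i]$, and (\ref{graphs}) gives $[(Rz_t(v_i))(t)]=T_2[v_i]$. Thus $[R_n(v_i)]=T_2[v_i]$ for every $n$. By the uniform convergence in Theorem \ref{trace},
\begin{equation}\label{limit}
[R_\infty(v_i)]=T_2[v_i].
\end{equation}

Let $v=\sum_\nu c_\nu e_\nu\in\Sigma$. Apply (\ref{limit}) to the sequences $(U_2^iv)_i$ and $(U_2^ie_\nu)_i$. Since $T_2$ is linear and $R_\infty$ commutes with $U_2$, we get
\[
\Big[U_2^i\Big(R_\infty(v)-\sum_\nu c_\nu R_\infty(e_\nu)\Big)\Big]=0 .
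\]
As $U_2$ is an isometry, $R_\infty(v)=\sum_\nu c_\nu R_\infty(e_\nu)$. In particular
\[
U_3R_\infty(e_0)=R_\infty(-e_0)=-R_\infty(e_0),
\]
so $R_\infty(e_0)=\lambda e_0$ for some scalar $\lambda$. Using $U_2$ again, we get $R_\infty(e_\nu)=\lambda e_\nu$ for all $\nu$. Hence $R_\infty(v)=\lambda v$ for all $v\in\Sigma$.

Every unit vector of $\widehat{\ell_q}$ is represented by a sequence in $\Sigma$, so $T_2=\lambda I$ by (\ref{limit}). Since $\widehat J$ is injective, $T_1=\lambda I$ by (\ref{graphs}). Since $\widehat A_0$ is onto, $T_V=\lambda I$ by Theorem \ref{kernels}(ii). We have shown that $T-\lambda I$ belongs to the set $\mathcal J$ of all operators $S$ on $X$ such that
\[
\widehat S(\widehat X)\subseteq\widehat V\subseteq\ker\widehat S .
\]
If $S,S'\in\mathcal J$, then $\widehat S\widehat{S'}=0$, so $SS'$ is compact.

If $P$ is a projection on $X$, then $(P-\lambda I)^2=(1-\lambda)^2P+\lambda^2(I-P)$ is compact for some $\lambda$. Hence $P$ or $I-P$ has finite rank. This proves (iii).

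Next we show that $Q$ is strictly singular. Suppose that it is an isomorphism on an infinite dimensional subspace $Y$. Since $W$ embeds into $\ell_q$, there is a projection $P$ of $W$ onto an infinite dimensional subspace of $Q(Y)$ \cite[I, Proposition 2.a.2]{LT}. Then $(Q|_Y)^{-1}PQ$ is a projection on $X$ of infinite rank which vanishes on $V$. This contradicts (iii).

Consequently every infinite dimensional subspace of $X$ contains a normalized weakly null sequence $(x_i)$ with $\|Qx_i\|\to0$, and so with ${\rm dist}(x_i,V)\to0$. A subsequence is equivalent to a normalized block basis of $V=\ell_q$, which proves (iv). Moreover $[x_i]\in\widehat V$, so $\lim_i\|Sx_i\|=0$ for every $S\in\mathcal J$. Thus all members of $\mathcal J$ are strictly singular, which proves (i). Since the identity is not strictly singular, $\mathcal J$ is exactly the set of strictly singular operators, and (ii) follows. \epf

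A subspace is \emph{hyperinvariant} for $T$ if it is invariant under every operator that commutes with $T$.

\begin{coro}\label{cor1}
Let $Y$ be the space $X$ of Theorem \ref{main} or its dual. Then $Y$ is not isomorphic to any of its proper subspaces or proper quotients. Every operator on $Y$ which is not a multiple of the identity has a non-trivial closed hyperinvariant subspace. In particular, every operator on $Y$ has a non-trivial closed invariant subspace.
\end{coro}

\pf By reflexivity, in both cases every operator on $Y$ has the form $T=\lambda I+S$ with $S^2$ compact. Suppose that $T$ is an isomorphic embedding or a surjection. Then so is $T^2$, and hence $\lambda\ne0$. The operators $\lambda I+\tau S$, $0\le\tau\le1$, are then invertible modulo the compact operators. So $T$ is Fredholm of index $0$, and therefore bijective. This proves the first assertion.

Now let $S\ne0$. If $S^2=0$, then $\ker S$ is a non-trivial hyperinvariant subspace for $T$. Otherwise we use the theorem of Lomonosov \cite{L} (see \cite{H} for real scalars): a non-zero compact operator on an infinite dimensional Banach space has a non-trivial closed hyperinvariant subspace. Such a subspace for $S^2$ is also hyperinvariant for $T$. \epf

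\begin{coro}\label{cor2}
For $1\le p<\infty$, the space $L_p$ has an infinite dimensional indecomposable subspace if and only if $p<2$. For $1<p<\infty$, it has an infinite dimensional indecomposable quotient if and only if $p>2$.
\end{coro}

\pf The first assertion follows from Theorem \ref{main} and the theorem of Kadec and Pe{\l}czy\'nski. The second follows by duality. \epf

We remark that the appearance of Szankowski's construction is no accident: an infinite dimensional subspace $Y$ of $L_p$, $1<p<\infty$, with property (i) of Theorem \ref{main} must fail the approximation property. Indeed, Feder \cite{Fd} showed that if a reflexive subspace of a space with an unconditional basis has the approximation property, then its identity is the pointwise unconditional sum of finite rank operators $K_n$. A gliding hump argument then gives a normalized basic sequence $(x_m)$ in $Y$ and a set $N\subseteq\mathbb N$ such that $T=\sum_{n\in N}K_n$ satisfies $Tx_{2m}-x_{2m}\to0$ and $Tx_{2m+1}\to0$. For no $\lambda$ is $T-\lambda I$ strictly singular. We do not know whether $L_p$ has an infinite dimensional indecomposable subspace with a basis.

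\end{document}
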